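\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cat}{{}^\frown}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\cf}{cf}

\title{Lipschitz indecomposable Banach spaces of every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every infinite cardinal $\lambda$ we construct, in ZFC, a Banach space $X$ of density character $\lambda$ in which a closed subspace is a Lipschitz retract only if it has finite dimension or finite codimension. More is true: each infinite-dimensional subspace contains a null sequence such that every Lipschitz retract of $X$ containing this sequence, linear or not, spans a subspace of finite codimension. The space $X$ has the Schur and Radon--Nikod\'ym properties, and every operator on it is a scalar multiple of the identity plus a compact operator.
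\end{abstract}

\maketitle

\section{Introduction}

This paper determines how few Lipschitz retracts a Banach space of a prescribed density can have among its subspaces. Subspaces of finite dimension or finite codimension are always retracts. We show that in every density there need not be any others.

We begin with the terminology of H\'ajek and Quilis \cite{HQ22}. Scalars are real and subspaces are closed. A subset $A$ of a metric space $M$ is a \emph{Lipschitz retract} if some Lipschitz map $M\to A$ is the identity on $A$. Let $\mathcal F(M)$ be the Lipschitz free space and $\delta\colon M\to\mathcal F(M)$ the canonical isometry (see \cite{GK03}). The set $A$ is an \emph{$\mathcal F$-Lipschitz retract} if $\mathcal F(A)$ is complemented in $\mathcal F(M)$. For infinite cardinals $\alpha\le\beta$ we consider the following properties.
\begin{itemize}
\item[-] $M$ has the \emph{Lipschitz RP$(\alpha,\beta)$} if each subset of density $\alpha$ lies in a Lipschitz retract of density $\beta$. The weaker \emph{$\mathcal F$-Lipschitz RP$(\alpha,\beta)$} is defined in the same way.
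\item[-] A Banach space has the \emph{CP$(\alpha,\beta)$} if each subspace of density $\alpha$ lies in a complemented subspace of density $\beta$.
\end{itemize}

The main results of \cite{HQ22} are a complete metric space with two points that lie in no separable Lipschitz retract, and, for each infinite cardinal $\Lambda$, a metric space failing the Lipschitz RP$(\Lambda,\Lambda)$. The same authors later built a complete metric space whose only separable Lipschitz retracts are singletons \cite{HQ23}. These constructions rest on disconnectedness and do not apply to Banach spaces. Their linear model is the theorem of Koszmider, Shelah and \'Swi\c{e}tek \cite{KSS18} that, under the Generalized Continuum Hypothesis, there are arbitrarily large indecomposable Banach spaces.

In a Banach space there is a further obstacle. Every separable subspace lies in a separable locally complemented one \cite{HM82}, and the latter is a Lipschitz retract of the whole space as soon as it is a Lipschitz retract of its own bidual. Kalton \cite{Kal11} found a nonseparable space which is not a Lipschitz retract of its bidual. Separable examples are recent: see Su\'arez de la Fuente \cite{Sua26}, who credits an earlier one to Acuaviva. Those results exclude one particular retraction. Our main theorem excludes all nontrivial retractions onto subspaces at once.

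\begin{theorem}\label{main}
For every infinite cardinal $\lambda$ there is a Banach space $X$ of density character $\lambda$, with the Schur and Radon--Nikod\'ym properties, such that:
\begin{itemize}
\item[(1)] Every infinite-dimensional subspace of $X$ contains a norm-null sequence $N$ with the following property. If $f\colon X\to X$ is Lipschitz and fixes every point of $N$, then the closed linear span of $f(X)$ has finite codimension in $X$.
\item[(2)] A subspace of $X$ is a Lipschitz retract of $X$ if and only if it has finite dimension or finite codimension.
\item[(3)] Every bounded operator on $X$ is a scalar multiple of the identity plus a compact operator.
\end{itemize}
\end{theorem}

No additional set-theoretic axiom is used. Statement (1) is optimal in two respects: $N$ cannot be finite, and finite codimension cannot be replaced by codimension zero. For $\lambda=\aleph_0$, statement (2) also holds in the reflexive space of Gowers and Maurey \cite{GM93}, because reflexive subspaces which are Lipschitz retracts are complemented \cite{Lin64}. That argument is not available in nonseparable spaces, since nonseparable reflexive spaces are decomposable. Statement (3) is a by-product of the proof; the first space with this property is due to Argyros and Haydon \cite{AH11}.

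The theorem contains a Banach space version of the examples in \cite{HQ22}, for all admissible pairs of cardinals simultaneously.

\begin{corollary}\label{cor}
Let $X$ and $N$ be as in Theorem \ref{main}. Every $\mathcal F$-Lipschitz retract of $X$ containing $N$, and every complemented subspace of $\mathcal F(X)$ containing $\delta(N)$, has density $\lambda$. Hence, whenever $\aleph_0\le\alpha\le\beta<\lambda$, the space $X$ fails the Lipschitz and the $\mathcal F$-Lipschitz RP$(\alpha,\beta)$, and $\mathcal F(X)$ fails the CP$(\alpha,\beta)$.
\end{corollary}

Section 2 constructs random finite-dimensional spaces between which every operator is close to a scalar. It follows the tradition of Gluskin \cite{Glu81} and Szarek \cite{Sza83}, and it uses iterated Khintchine inequalities as in \cite{HP93} and a truncation inspired by \cite{HMu07}.

In section 3 these spaces are glued by the Kisliakov push-outs used by Pisier \cite{Pis83}, Bourgain and Pisier \cite{BP83} and, in the nonseparable setting, L\'opez-Abad \cite{LA13}. The use of $K$-convexity to lift random series comes from \cite{Pis83}. As in Enflo's argument \cite{Enf73}, approximate coefficients converge along chains of growing dimension. An operator thereby induces a linear analogue of an elementary embedding of the index structure.

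In section 4 we show that this embedding is trivial for derivatives of a globally defined Lipschitz map, and we prove Theorem \ref{main}. The argument combines cofinal sequences, as in the rigid relations of Vop\v{e}nka, Pultr and Hedrl\'in \cite{VPH65}, with Kuratowski's free set argument \cite{Kur51}. Its use against a stable selection rule was suggested by \cite{BHMSY19}.

Throughout, $a\lesssim b$ means $a\le Cb$ with an absolute constant $C$.

\section{Finite-dimensional spaces with few operators}

For $n=2^k$ let $H_n$ be the Euclidean space of $n\times n$ matrices. We write $|\cdot|$ for the Euclidean (Hilbert--Schmidt) norm of vectors, matrices and linear maps, and $\|\cdot\|_p$ for the Schatten norms. Let $\Theta$ be the transposition on $H_n$. Fix a symmetric orthogonal map $J$ of $H_n$ with $\tr J=0$, and put
$$S_n=\ker(\Id-J),\qquad L=n^{1/24}.$$

A \emph{type} is a pair $\tau=(n,i)$ with $n=2^k$, $k\ge k_0$ and $i\in\{0,1,2\}$. To each type we will attach two rotations $U_1,U_2\in SO(H_n)$. Let $B_\tau$ be $H_n$ with the norm whose dual norm is
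$$\|y\|_*=\max\{|y|,\ L\|U_1^*y\|_4,\ L\|U_2^*y\|_4\}.$$
For $x\in H_n$, $g,h\in\mathbb R^n$ and $t=1,2$ we have
\begin{equation}\label{basic}
L^{-1}|x|\le\|x\|\le|x|,\qquad \|U_t(gh^T)\|\le L^{-1}|g||h|.
\end{equation}
The objects attached to a second type $\tau'$ carry primes. From now on $G\in H_n$ and $g,h\in\mathbb R^n$ are independent standard Gaussian vectors. For a linear map $A$ from $H_n$ to a Banach space, set
$$w(A)=\E\|AG\|,\qquad w_t(A)=\E\|AU_t(gh^T)\|\quad(t=1,2).$$
The goal of this section is the following statement.

\begin{theorem}\label{finite}
The integer $k_0$ and the rotations can be chosen so that, for all types $\tau,\tau'$:
\begin{itemize}
\item[(i)] In $B_\tau$ we have $|x|\lesssim\|x\|$ for $x\in S_n$, and $\E\dist(G,S_n)\gtrsim n$.
\item[(ii)] For all linear maps $A_1,A_2\colon H_n\to B_{\tau'}$ and $\rho\colon H_n\to S_{n'}\subset B_{\tau'}$ there is a scalar $c$, with $c=0$ unless $\tau=\tau'$, such that
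$$w(A_1-c\,\Id)+w(\rho)\lesssim w(A_1-A_2-\rho)+L^{2/3}\big(w_1(A_1)+w_2(A_2)\big).$$
\end{itemize}
\end{theorem}

\subsection{Choice of the rotations}
A linear map $\varphi\colon H_n\to H_{n'}$ has entries $\varphi(e_{ij})_{pq}$. We arrange them into four matrices, with the following row and column indices:
$$[\varphi]_0\colon p\,|\,(q,i,j),\quad [\varphi]_1\colon (p,i)\,|\,(q,j),\quad [\varphi]_2\colon (p,j)\,|\,(q,i),\quad [\varphi]_3\colon (p,i,j)\,|\,q.$$
Thus $[\varphi]_2=[\varphi\Theta]_1$. The singular values of $[\varphi]_0$ and $[\varphi]_3$ do not change if $\varphi$ is composed on the right with an orthogonal map. The matrix $[\Id]_1$ has rank one and norm $n$, and $[\Theta]_1$ is a permutation matrix.

A map is \emph{elementary} if it has the form $x\mapsto axb^T$ or $x\mapsto ax^Tb^T$, with $n'\times n$ matrices satisfying $|a|,|b|\le1$. These are the maps for which $[\cdot]_1$, respectively $[\cdot]_2$, has rank at most one and norm at most one.

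\begin{lemma}\label{random}
There is a choice of $k_0$ and of the rotations with the following properties. Here $s,s',t,t'\in\{1,2\}$ and $\iota\in\{0,1\}$, and we assume that $\iota=1$ or $s\ne s'$.
\begin{itemize}
\item[(a)] If $t\neq t'$ and $e,e'\in\{0,1\}$, then $\|[\Theta^eU_t^*U_{t'}\Theta^{e'}]_1\|_\infty\lesssim1$.
\item[(b)] If $n\le n'^{3/2}$ and $\alpha,\alpha'\colon H_n\to H_{n'}$ are elementary, then
$$F=\langle J^\iota U'_s\alpha U_t^*,\,U'_{s'}\alpha'U_{t'}^*\rangle$$
satisfies $|F|\le L'^{-4}$, except when $\tau=\tau'$, $\iota=0$ and $(s,s')=(t,t')$. In that case $|F-n^{-2}\tr\alpha\tr\alpha'|\le L^{-4}$.
\item[(c)] $|\langle J^\iota U_sy,U_{s'}y'\rangle|\le L^{-4}|y||y'|$ for all rank one matrices $y,y'\in H_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Take all rotations independent and Haar distributed. A function on $SO(m)^2$ which is $\Lambda$-Lipschitz for $|\cdot|$ deviates from its mean by more than $u$ with probability at most $2\exp(-cmu^2/\Lambda^2)$, where $c>0$ is absolute \cite[Theorem 5.17]{Mec19}. Applying this to $1/4$-nets of the unit sphere of $\mathbb R^{n^2}$ gives (a), with probability of failure at most $e^{-n}$ for each type.

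For (b) we condition on $U_1,U_2$ if $\tau\ne\tau'$. We have
$$F=\tr\big(\alpha^*\,(U_s'^*J^\iota U'_{s'})\,\alpha'\,(U_{t'}^*U_t)\big).$$
A Haar rotation $U$ of $\mathbb R^m$, $m\ge3$, satisfies $\E U=0$, $\E UZU^*=m^{-1}(\tr Z)\Id$ and $\E UZU=m^{-1}Z^*$. As $\tr J=0$, it follows that $\E F=0$ unless $\tau=\tau'$, $s\neq s'$ and $t\neq t'$. If these three conditions hold and $(s,s')=(t,t')$, then $\E F$ is $n^{-2}\tr\alpha\tr\alpha'$ for $\iota=0$ and is $0$ for $\iota=1$. If they hold and $(s,s')=(t',t)$, then $|\E F|\le n^{-2}$.

It remains to bound $F-\E F$, which is a four-linear form of norm at most $2$ in the matrices defining $\alpha$ and $\alpha'$. Let $\mathcal K_r$ be the set of $n'\times n$ matrices of rank at most $r$ and operator norm at most $r^{-1/2}$. Grouping singular values, each of the four matrices is a sum of at most $1+\log_2n'$ matrices from sets $\mathcal K_r$ with $r\le n'$ dyadic.

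Suppose that they belong to $\mathcal K_{r_1},\dots,\mathcal K_{r_4}$, and let $r=\max r_i$. As a function of $(U_1',U_2')$, $F$ has Lipschitz constant
$$\lesssim\min\{\|\alpha\|_\infty,\|\alpha'\|_\infty\}\le r^{-1/2}.$$
So $|F-\E F|>n'^{-1/5}$ has probability at most $2\exp(-c'rn'^{8/5})$. Each $\mathcal K_{r_i}$ has a $1/n'$-net with at most $\exp(Crn'^{3/2}\log n')$ elements. For large $n'$ we conclude that, outside an event of probability $e^{-n'}$,
$$|F-\E F|\lesssim(\log n')^4n'^{-1/5}\quad\text{for all }\alpha,\alpha'.$$
This gives (b), because $L'^{-4}=n'^{-1/6}$. For large $k_0$, the probabilities of failure over all types and pairs of types add up to less than one.

Finally, (c) is the case of (b) with two different types of the same size, $t=t'$, $\alpha=\langle\cdot,e_{11}\rangle y$ and $\alpha'=\langle\cdot,e_{11}\rangle y'$.
\end{proof}

\subsection{Gaussian averages}
We use three classical facts; see \cite{Pis89} for the first two and \cite{LP86} for the third.
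\begin{itemize}
\item[(G1)] The $L_1$ and $L_2$ norms of a Gaussian series in a Banach space are equivalent, with absolute constants. By iteration the same holds for bilinear forms in $(g,h)$.
\item[(G2)] If a Banach space has type $2$, then the orthogonal projection onto linear functions of a Gaussian vector is bounded on $L_2$ with values in the space or in its dual. The bound depends only on the type constant.
\item[(G3)] $(\E\|\sum g_ix_i\|_4^4)^{1/4}$ is at most an absolute constant times the larger of the Schatten $4$-norms of the block row and the block column formed by the matrices $x_i$.
\end{itemize}
The spaces $B_\tau^*$ have uniformly bounded type $2$ constants. Hence (G2) applies uniformly to $B_\tau$ and $B_\tau^*$. By Fubini's theorem, the projection onto bilinear forms in $(g,h)$ is uniformly bounded as well.

Given $\tau,\tau'$ and $\varphi\colon H_n\to H_{n'}$, put $N_{s,t,e}(\varphi)=\|[U_s'^*\varphi U_t]_e\|_4$ and
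$$w^*(\varphi)=\max_{s,\ e\in\{0,3\}}\{|\varphi|,L'N_{s,1,e}(\varphi)\},\qquad w_t^*(\varphi)=\max_{s,\ 0\le e\le3}\{|\varphi|,L'N_{s,t,e}(\varphi)\}.$$
Note that $w^*\le w_t^*$. Both $G$ and $U_t(gh^T)$ have identity covariance, so
$$\langle\varphi,A\rangle=\E\langle\varphi G,AG\rangle=\E\langle\varphi U_t(gh^T),AU_t(gh^T)\rangle.$$
By (G3) we have $(\E\|\varphi G\|_*^2)^{1/2}\lesssim w^*(\varphi)$. The reverse estimate follows from Jensen's inequality $|\E\,yy^T|\le\E\|y\|_4^2$, applied to $y=U_s'^*\varphi G$ and to its transpose. Together with (G1) and (G2), this shows that
\begin{equation}\label{dual}
w^*\text{ is uniformly equivalent to the dual norm of }w\text{ on maps }H_n\to B_{\tau'}.
\end{equation}
Applying (G3) first in $h$ and then in $g$, and using (G1), we also get
\begin{equation}\label{dualt}
|\langle\varphi,A\rangle|\lesssim w_t^*(\varphi)\,w_t(A).
\end{equation}

\subsection{Splitting of functionals}
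The next lemma is what makes our estimates uniform when $n'$ is much larger than $n$.

\begin{lemma}\label{truncate}
Let $\Lambda\ge1$ and let $\varphi\colon H_n\to H_{n'}$ satisfy $|\varphi|\le1$ and $\|[\varphi]_0\|_4,\|[\varphi]_3\|_4\le1/\Lambda$. There is a map $\beta$ with $|\beta|\le1$ and $\|[\beta]_1\|_1\le\Lambda^2$ such that
$$\|[\varphi-\beta]_1\|_4,\ \|[\beta]_0\|_4,\ \|[\beta]_3\|_4\lesssim1/\Lambda,\qquad \|[\beta V]_1\|_4\lesssim\|[V]_1\|_\infty^{1/2}/\Lambda$$
for every orthogonal map $V$ of $H_n$.
\end{lemma}

\begin{proof}
After multiplying the values of $\varphi$ on both sides by orthogonal matrices, we may assume that the two matrices
$$\sum_{ij}\varphi(e_{ij})\varphi(e_{ij})^T,\qquad\sum_{ij}\varphi(e_{ij})^T\varphi(e_{ij})$$
are diagonal, with entries $(u_p)$ and $(v_q)$. Then $\sum u_p^2,\sum v_q^2\le\Lambda^{-4}$. Put $M_l=2^l\Lambda^{-4}$ for $l\ge0$. The \emph{height} of $p$ is the least $l$ with $u_p\le M_l$, and the height of $q$ is defined likewise.

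Let $\varphi_l$ keep the entries for which $p$ has height $l$ and $q$ has height at most $l$. Let $\tilde\varphi_l$ keep those for which $q$ has height $l$ and $p$ has smaller height. Then $\varphi=\sum_l(\varphi_l+\tilde\varphi_l)$ and
\begin{equation}\label{heights}
\sum_lM_l(|\varphi_l|^2+|\tilde\varphi_l|^2)\le M_0+2\sum u_p^2+2\sum v_q^2\le5\Lambda^{-4}.
\end{equation}

Write $\varphi_l(x)=\sum_r\sigma_ra_rxb_r^T$ according to the singular value decomposition of $[\varphi_l]_1$. Since $(a_r)$ and $(b_r)$ are orthonormal,
$$\sum_r\sigma_r^2a_ra_r^T=[\varphi_l]_0[\varphi_l]_0^T\le M_l\,\Id,\qquad\sum_r\sigma_r^2b_rb_r^T=[\varphi_l]_3^T[\varphi_l]_3\le M_l\,\Id.$$
Let $\beta_l$ be the sum of the terms with $\sigma_r>M_l^{1/2}$. Then $[\varphi_l-\beta_l]_1$, $[\beta_l]_0$ and $[\beta_l]_3$ have operator norm at most $M_l^{1/2}$. Moreover, summing over the retained terms,
$$[\beta_lV]_1=\sum_r\sigma_r(a_r\otimes\Id)[V]_1(b_r\otimes\Id)^T.$$
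For these terms both $\sum\sigma_ra_ra_r^T$ and $\sum\sigma_rb_rb_r^T$ are at most $M_l^{1/2}\Id$. The Cauchy--Schwarz inequality gives $\|[\beta_lV]_1\|_\infty\le M_l^{1/2}\|[V]_1\|_\infty$.

Let $(C_l)$ be any of these four sequences of matrices. Then $|C_l|\le|\varphi_l|$ and $\|C_l\|_\infty^2\le K^2M_l$, with $K=1$ or $K=\|[V]_1\|_\infty$. The $C_l$ are supported on disjoint sets of rows. Hence, by \eqref{heights},
$$\Big\|\sum_lC_l\Big\|_4^4=\Big|\sum_lC_l^TC_l\Big|^2\le2\sum_{l'\le l}\|C_{l'}\|_\infty^2|C_l|^2\le20K^2\Lambda^{-4}.$$
Define $\tilde\beta_l$ from $\tilde\varphi_l$ in the same way; now the supports are disjoint sets of columns. Put $\beta=\sum_l(\beta_l+\tilde\beta_l)$. The estimates of the $4$-norms follow, and $|\beta|\le|\varphi|$. The sum of all retained singular values is at most $M_0^{-1/2}|\varphi|^2\le\Lambda^2$.
\end{proof}

\begin{lemma}\label{split}
Let $n\le n'^{3/2}$ and $\{t,\bar t\}=\{1,2\}$. Let $\varphi\colon H_n\to H_{n'}$ satisfy $w^*(\varphi)\le1$, and also $\tr\varphi=0$ if $\tau=\tau'$. There is a map $\psi$ with values in $S_{n'}^\perp$ such that $w_t^*(\varphi-\psi)\lesssim1$ and $w_{\bar t}^*(\psi)\lesssim1$.
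\end{lemma}

\begin{proof}
For $s,e\in\{1,2\}$ apply Lemma \ref{truncate} to $U_s'^*\varphi U_t\Theta^{e-1}$ with $\Lambda=L'$. If $\beta$ is the resulting map, put $\beta_{s,e}=U'_s\beta\Theta^{e-1}U_t^*$. Then $|\beta_{s,e}|\le1$, and $\beta_{s,e}$ is a combination of maps $U_s'\alpha U_t^*$, with $\alpha$ elementary and with coefficients of $\ell_1$-norm at most $L'^2$. By Lemma \ref{truncate}, Lemma \ref{random}(a) and $\|[\Theta]_1\|_\infty=1$,
\begin{equation}\label{same}
N_{s,t,e}(\varphi-\beta_{s,e})\lesssim1/L',\qquad N_{s,t',e'}(\beta_{s,e})\lesssim1/L'\ \text{ if }(t',e')\ne(t,e).
\end{equation}
We claim that, for all $t'$ and $e'$,
\begin{equation}\label{other}
N_{s',t',e'}(J^\iota\beta_{s,e})\lesssim1/L'\quad\text{if }\iota=1\text{ or }s'\ne s.
\end{equation}
Since $\|C\|_4^2\le\|C\|_\infty|C|$, it suffices to bound the corresponding operator norm by $L'^{-2}$.

Let $e'=0$; the case $e'=3$ is symmetric. We must test against maps $x\mapsto v(Dx)^T$ with $|v|,|D|\le1$. An elementary map can be written as $\sum\sigma_i\langle\cdot,x_i\rangle y_i$, with $(x_i)$ orthonormal, $y_i$ of rank one and norm one, and $\sum\sigma_i^2\le1$. By Lemma \ref{random}(c), its contribution is at most $L'^{-4}\sum\sigma_i|Dx_i|\le L'^{-4}$, as required.

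If $e'\in\{1,2\}$, the bound follows from Lemma \ref{random}(b), apart from the exceptional case $\tau=\tau'$, $\iota=0$, $s=t$, $s'=t'$. In that case it follows for $\beta_{t,e}-n^{-2}(\tr\beta_{t,e})\Id$, so we only need $|\tr\beta_{t,e}|\lesssim n/L$. For $e=1$,
$$|\tr\beta_{t,1}|=|\tr(\varphi-\beta_{t,1})|\le n\,N_{t,t,1}(\varphi-\beta_{t,1})\lesssim n/L.$$
For $e=2$, the elementary maps $x\mapsto ax^Tb^T$ have trace at most $1$ in absolute value, so $|\tr\beta_{t,2}|\le L^2\le n/L$. This proves \eqref{other}.

By \eqref{same} and \eqref{other}, the map $\psi=(\Id-J)\sum_{s,e}\beta_{s,e}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
(i) Let $x\in S_n$ with $|x|=1$. Let $U_s^*y_s$ be the part of the singular value decomposition of $U_s^*x$ with singular values above $L^{-2}$, so that $\|U_s^*y_s\|_1\le L^2$. Put $z=x-(\Id-J)(y_1+y_2)$. Then $\langle z,x\rangle=1$ and $|z|\le5$. By Lemma \ref{random}(c), $\|U_s^*z\|_\infty\le4L^{-2}$ for $s=1,2$. Hence $\|z\|_*\lesssim1$, and $\|x\|\gtrsim1$.

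Next let $\varphi_0=(\Id-J)/n$, considered as a map into $B_\tau^*$. It has values in $S_n^\perp$, trace $n$, and $|\varphi_0|=\sqrt2$. Since $\|\varphi_0\|_\infty=2/n$, we have $N_{s,1,e}(\varphi_0)\le2n^{-1/4}$ for $e=0,3$. So $w^*(\varphi_0)\lesssim1$, and by (G1)
$$n=\E\langle\varphi_0G,G\rangle\le\E\big(\|\varphi_0G\|_*\dist(G,S_n)\big)\lesssim\E\dist(G,S_n).$$

(ii) Put $D=A_1-A_2-\rho$. If $n'<n^{2/3}$, then \eqref{basic} and (G1) give
$$w(A_t)\le|A_t|\lesssim L'w_t(A_t)\le L^{2/3}w_t(A_t),$$
and we take $c=0$.

Otherwise put $Q=w(D)+w_1(A_1)+w_2(A_2)$. Let $\varphi,\psi$ be as in Lemma \ref{split} with $t=1$. As $\langle\psi,\rho\rangle=0$, \eqref{dual} and \eqref{dualt} yield
$$\langle\varphi,A_1\rangle=\langle\varphi-\psi,A_1\rangle+\langle\psi,D\rangle+\langle\psi,A_2\rangle\lesssim Q.$$
By the Hahn--Banach theorem, $w(A_1-c_1\Id)\lesssim Q$ for a scalar $c_1$ which vanishes unless $\tau=\tau'$. Symmetrically, $w(A_2-c_2\Id)\lesssim Q$. Thus $w((c_1-c_2)\Id-\rho)\lesssim Q$. When $\tau=\tau'$, pairing with $\varphi_0$ shows that $n|c_1-c_2|\lesssim Q$. As $w(\Id)\le n$, we get $w(\rho)\lesssim Q$ in all cases.
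\end{proof}

\section{Construction of the Banach space}

Fix an infinite cardinal $\lambda$. Let $\eta>0$ be an absolute constant, small enough for the three absorption arguments in subsection \ref{sub:piece}. For $n=2^k$ we write $\eps_k=L^{-1/3}=2^{-k/72}$.

\subsection{The index structure and the gluing}
Take a regular cardinal $\chi>\beth_\omega(\lambda)$ and a well-ordering $<^*$ of $H(\chi)$, the family of sets of hereditary cardinality less than $\chi$. Let $\I$ be an elementary submodel of $(H(\chi),\in,<^*)$ with $|\I|=\lambda$ and $\lambda+1\subset\I$. We add to $\I$ a constant for $\lambda$ and a symbol for a bijection of $\lambda$ onto $\I$. Formulas and definability refer to this structure.

Let $\T$ be the set of nonempty finite tuples of elements of $\I$. Enumerate the formulas as $(\phi_k)$ and the positive integers as $(i_k)$, repeating each infinitely often. For $a\in\T$ put $\col_k(a)=1$ if $a$ is long enough to be substituted in $\phi_k$ and satisfies it, and $\col_k(a)=0$ otherwise. Let $\partial_ka$ be $a$ with its $i_k$-th entry deleted if $a$ has length at least $\max\{2,i_k\}$, and $\partial_ka=a$ otherwise.

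Each $y\in\I$ will be given an integer $k(y)\ge k_0$. We put $k(a)=\max_ik(a_i)$. A \emph{piece} is a pair $\gamma=(a,k)$ with $a\in\T$ and $k\ge k(a)$, and $k$ is its \emph{level}. Its type is $(2^k,2)$ if $k=k(a)$, and $(2^k,\col_k(a))$ otherwise. Let $B_\gamma\supset S_\gamma$ be a copy of the pair $B_\tau\supset S_{2^k}$ for this type $\tau$. Set
$$W=\Big(\bigoplus_\gamma B_\gamma\Big)_{\ell_1},\qquad R=\Big(\bigoplus_\gamma S_\gamma\Big)_{\ell_1}\subset W.$$
For $M\subset\I$, a piece is \emph{over $M$} if its tuple has entries in $M$. Let $W(M)$ be the sum of those pieces.

Split $\I$ into sets $\I_0,\I_1,\dots$ of size $\lambda$. By recursion on $r$, choose for $y\in\I_r$ the integer $k=k(y)$ and an operator
$$u_y\colon S_{(y,k)}\to W(\I_0\cup\dots\cup\I_{r-1}),\qquad\|u_y\|\le\eta,$$
whose range involves only finitely many pieces. We do this so that, for each $k$, the $u_y$ with $y\in\I_r$ and $k(y)=k$ are dense among all operators of norm at most $\eta$ between these spaces.

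Since $\dim S_{2n}=2n^2$, there are isometries $V_1,V_2\colon H_n\to S_{2n}$ with orthogonal ranges spanning $S_{2n}$. Define $\Phi\colon R\to W$ piece by piece:
\begin{itemize}
\item[-] On $S_{(a,k(a))}$, let $\Phi=u_y$ if $a=(y)$, and $\Phi=0$ if $a$ is longer.
\item[-] On $S_{(a,k+1)}$ with $k\ge k(a)$, let $\Phi V_1x$ be $\eta'x$ placed in $B_{(a,k)}$, and let $\Phi V_2x$ be $\eta'x$ placed in $B_{(\partial_ka,k)}$.
\end{itemize}
By Theorem \ref{finite}(i) we can fix an absolute constant $\eta'>0$ for which $\|\Phi\|\le\eta$. Our space is
$$X=W/(\Id-\Phi)R.$$
Let $\pi$ be the quotient map and $j_\gamma=\pi|_{B_\gamma}$. By construction,
\begin{equation}\label{links}
j_{y,k(y)}|_{S_{(y,k(y))}}=\pi u_y,\qquad j_{a,k+1}V_1=\eta'j_{a,k},\qquad j_{a,k+1}V_2=\eta'j_{\partial_ka,k}.
\end{equation}

We call a countable set $M\subset\I$ \emph{full} if the $u_y$, $y\in M$, take values in $W(M)$ and, for each $k$, those with $k(y)=k$ are dense among the operators into $W(M)$ of norm at most $\eta$. Put $X_M=\pi W(M)$. A closing-off argument shows that each countable subset of $\I$ lies in a full set. Hence each separable subspace of $X$ lies in some $X_M$ with $M$ full.

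\begin{proposition}\label{schur}
If $M$ is full, then $\pi\colon W(M)\to X_M$ is a metric quotient map. The space $X$ has the Schur and Radon--Nikod\'ym properties.
\end{proposition}

\begin{proof}
Call a set $\Gamma$ of pieces \emph{closed} if $\Phi$ maps $R_\Gamma$ into $W_\Gamma$, where the subscript denotes the sum over $\Gamma$. Let $\Gamma$ be closed and $x\in W_\Gamma$. Split $\rho\in R$ as $\rho_0+\rho_1$, with $\rho_0\in R_\Gamma$ and $\rho_1$ supported outside $\Gamma$. Then
$$\|x-(\Id-\Phi)\rho\|\ge\|x-(\Id-\Phi)\rho_0\|+(1-\eta)\|\rho_1\|.$$
So $\pi W_\Gamma=W_\Gamma/(\Id-\Phi)R_\Gamma$ isometrically. This gives the first assertion.

Each $\Phi S_\gamma$ involves finitely many pieces, and this dependence is well-founded: order the pieces first by the largest $r$ for which the tuple meets $\I_r$, and then by level. The pieces over $M$ can therefore be enumerated so that all initial segments are closed. Thus $X_M$ is the closure of an increasing union of finite-dimensional spaces, each obtained from the previous one $E$ as
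$$(B\oplus_1E)/\{(s,-us)\colon s\in S\},\qquad S\subset B,\quad\|u\colon S\to E\|\le\eta<1.$$
By \cite[Theorem 1.6]{BP83}, every such limit has the Schur and Radon--Nikod\'ym properties. Both properties are separably determined.
\end{proof}

\subsection{Operators from one piece into $X$}\label{sub:piece}
For $x\in B_\gamma$ put
$$p_\gamma(x)=(1-\eta)\dist(x,S_\gamma)-\eta\|x\|.$$
This function is absolutely homogeneous and $1$-Lipschitz for $|\cdot|$, and it depends only on the type of $\gamma$. For $x\in W$ and $\rho\in R$,
$$\|x-(\Id-\Phi)\rho\|\ge\sum_\gamma\big(\|x_\gamma-\rho_\gamma\|-\eta\|\rho_\gamma\|\big)\ge\sum_\gamma p_\gamma(x_\gamma).$$
Together with Theorem \ref{finite}(i), for small $\eta$ this gives
\begin{equation}\label{lower}
\|\pi x\|\ge\sum_\gamma p_\gamma(x_\gamma),\qquad\E\,p_\gamma(G)\gtrsim n.
\end{equation}
In particular $X$ has density character $\lambda$, and, with $n=2^k$,
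\begin{equation}\label{unique}
w\Big(\sum_bc(b)j_{b,k}\Big)\gtrsim n\|c\|_1
\end{equation}
for every $c\in\ell_1(\T)$ supported on tuples with $k(b)\le k$.

\begin{lemma}\label{lift}
Let $\tau$ be a type and $t\in\{1,2\}$. Every linear map $A\colon H_n\to X$ has a linear lifting $\tilde A\colon H_n\to W$ with $w_t(\tilde A)\lesssim w_t(A)$.
\end{lemma}

\begin{proof}
Put $z=U_t(gh^T)$. For a Banach space $E$, let $d_E$ denote the distance in $L_1(E)$ to the closed subspace of linear functions of $z$, that is, of bilinear forms in $(g,h)$.

Let $(B,S)=(B_\gamma,S_\gamma)$ and $\sigma\in L_1(S)$. We first show that $d_S(\sigma)\lesssim d_B(\sigma)$. Suppose that $D$ is linear and $\E\|\sigma-Dz\|=d$. Modulo $S$, the function $Dz$ has $L_1$ norm at most $d$, hence $L_2$ norm $\lesssim d$ by (G1). Lift it to $L_2(B)$ and project onto the bilinear forms, using (G2). This gives a linear $D'$ with $\E\|D'z\|\lesssim d$ such that $D-D'$ has values in $S$. Then $\E\|\sigma-(D-D')z\|\lesssim d$, as required.

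Summing over the pieces, $d_R(\rho)\lesssim d_W(\rho)$ for $\rho\in L_1(R)$. Since $d_W(\Phi\rho)\le\eta\,d_R(\rho)$, for small $\eta$ we obtain
$$d_R(\rho)\lesssim d_W((\Id-\Phi)\rho).$$

Now take any linear lifting $A_0$ of $A$, and take $x\in L_1(W)$ with $\pi x=Az$ and $\E\|x\|\le2w_t(A)$. Then $x=A_0z+(\Id-\Phi)\rho$ with $\rho\in L_1(R)$, and so $d_R(\rho)\lesssim w_t(A)$. Choose a linear $\rho_0\colon H_n\to R$ with $\E\|\rho-\rho_0z\|\lesssim w_t(A)$, and put $\tilde A=A_0+(\Id-\Phi)\rho_0$.
\end{proof}

\begin{proposition}\label{coeff}
Let $\tau=(n,i)$ with $n=2^k$. For every operator $A\colon B_\tau\to X$ there is $c(A)\in\ell_1(\T)$, supported on the tuples $b$ for which $(b,k)$ is a piece of type $\tau$, such that
$$w\Big(A-\sum_bc(A)(b)\,j_{b,k}\Big)\lesssim\eps_kn\|A\|,\qquad\|c(A)\|_1\lesssim\|A\|.$$
\end{proposition}

\begin{proof}
By \eqref{basic} and Lemma \ref{lift}, $A$ has liftings $A_1,A_2$ with $w_t(A_t)\lesssim n\|A\|/L$. Write $A_1-A_2=(\Id-\Phi)\rho$ with $\rho\colon H_n\to R$ linear. Apply Theorem \ref{finite}(ii) to the components of $A_1,A_2,\rho$ in each piece $\gamma$. As $w$ and $w_t$ are additive over $\ell_1$-sums, we obtain scalars $c_\gamma$ with
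$$\sum_\gamma w\big((A_1)_\gamma-c_\gamma\Id\big)+w(\rho)\lesssim w(\Phi\rho)+\eps_kn\|A\|\le\eta\,w(\rho)+\eps_kn\|A\|.$$
For small $\eta$ the term $\eta\,w(\rho)$ is absorbed. In particular $(c_\gamma)$ is summable, and applying $\pi$ gives the first estimate. The second follows from \eqref{unique} and $w(A)\le n\|A\|$.
\end{proof}

We fix a choice of $c(A)$ for every $A$. By \eqref{unique}, it is determined up to an error $\lesssim\eps_k\|A\|$, and
\begin{equation}\label{cont}
\|c(A)-c(A')\|_1\lesssim\|A-A'\|+\eps_k(\|A\|+\|A'\|).
\end{equation}

\subsection{Coefficients of operators on $X_M$}
We regard elements of $\ell_1(\T)$ as signed measures, and write $\mathbf 1_a$ for the unit mass at $a$.

\begin{proposition}\label{limit}
Let $M$ be full and let $T\colon X_M\to X$ be an operator. For each tuple $a$ with entries in $M$, the limit $c_a(T)=\lim_kc(Tj_{a,k})$ exists in $\ell_1(\T)$. Moreover:
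\begin{itemize}
\item[(i)] $\|c_a(T)-c(Tj_{a,k})\|_1\lesssim\eps_k\|T\|$ for $k\ge k(a)$.
\item[(ii)] Every tuple in the support of $c_a(T)$ has the same length as $a$ and satisfies the same formulas.
\item[(iii)] If $a$ has length at least two and $\partial$ deletes the entry in a given position, then $c_{\partial a}(T)$ is the image of $c_a(T)$ under $\partial$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k\ge k(a)$ and $c=c(Tj_{a,k+1})$. The piece $(a,k+1)$ is not of type $(2^{k+1},2)$, so $c$ is supported on tuples with $k(b)\le k$. Compose the approximation of Proposition \ref{coeff} with $V_1$ and with $V_2$; this does not increase $w$. By \eqref{links} and \eqref{unique},
$$\|c-c(Tj_{a,k})\|_1+\|(\partial_k)_*c-c(Tj_{\partial_ka,k})\|_1\lesssim\eps_k\|T\|.$$
Since $(\eps_k)$ is geometric, the limit exists and (i) holds. If $b$ and $a$ differ in length or on a formula, then $\col_k(a)\ne\col_k(b)$ for infinitely many $k$. For all large such $k$ we have $c(Tj_{a,k})(b)=0$, which gives (ii). For (iii), pass to the limit along those $k$ for which $i_k$ is the given position.
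\end{proof}

For $n=2^k$, fix a linear map $e_k\colon S_n\to\ell_1$ with $|x|/2\le\|e_kx\|\le|x|$. Let $G_k$ be a standard Gaussian vector in $S_n$.

\begin{proposition}\label{compact}
Suppose that $T\colon X_M\to X$ and $t\in\mathbb R$ satisfy $c_{(y)}(T)=t\mathbf 1_{(y)}$ for all $y\in M$. Then, for every operator $v\colon\ell_1\to X_M$ and every $k\ge k_0$,
\begin{equation}\label{small}
\E\|(T-t\,\Id)ve_kG_k\|\lesssim\eps_k2^k\|T\|\|v\|.
\end{equation}
Consequently $T-t\,\Id$ is compact.
\end{proposition}

\begin{proof}
If $y\in M$ and $k(y)=k$, then Propositions \ref{coeff} and \ref{limit}(i) give
$$w((T-t\,\Id)j_{y,k})\lesssim\eps_k2^k\|T\|.$$
Restricting to $S_n$ and using \eqref{links}, the same bound holds for $\E\|(T-t\,\Id)\pi u_yG_k\|$. As $M$ is full, it holds with $u_y$ replaced by any operator into $W(M)$ of norm at most $\eta$. The operator $v$ lifts to $W(M)$ with norm at most $2\|v\|$. Since $|x|\lesssim\|x\|$ on $S_n$, \eqref{small} follows.

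If $T-t\,\Id$ were not compact, the Schur property and Rosenthal's $\ell_1$ theorem would provide $v$ such that $(T-t\,\Id)v$ is an isomorphic embedding. This contradicts \eqref{small} for large $k$.
\end{proof}

\section{Lipschitz maps on $X$}

In this section a \emph{Gaussian vector} is a centered Gaussian random vector $x$ in $X$ supported by a finite-dimensional subspace. The smallest such subspace is denoted by $E(x)$. Fix a $1$-Lipschitz map $f\colon X\to X$.

\subsection{Derivatives and their stability}
We use the standard smoothing procedure (see \cite[Chapters 6 and 7]{BL00}). The map $z\mapsto\E f(x+z)$ is smooth and $1$-Lipschitz on $E(x)$. Let $T_x\colon E(x)\to X$ be its derivative at $0$. Differentiating the Gaussian density gives
\begin{equation}\label{stein}
T_xz=\E[f(x)\ell_z(x)],
\end{equation}
where $\ell_z$ is a linear functional depending only on $z$ and on the law of $x$. For a Gaussian vector $y$ independent of $x$ and $z\in E(x)$, we have likewise $T_{x+y}z=\E[f(x+y)\ell_z(x)]$. Hence there is a constant $C_x$ with
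\begin{equation}\label{perturb}
\|T_{x+y}|_{E(x)}-T_x\|\le C_x\,\E\|y\|.
\end{equation}

\begin{definition}
An operator $T\colon X_M\to X$, with $M$ full and $\|T\|\le1$, is a \emph{derivative} of $f$ if the following holds. For every piece $\gamma$ over $M$ and every $\eps>0$ there is a Gaussian vector $x$ with $E(x)\supset j_\gamma B_\gamma$ and $\|(T-T_x)j_\gamma\|<\eps$.
\end{definition}

\begin{lemma}\label{exist}
Let $M$ be full, $E(x)\subset X_M$ and $\eps>0$. There is a derivative $T\colon X_M\to X$ with $\|T|_{E(x)}-T_x\|<\eps$ whose range lies in the closed linear span of $f(X)$.
\end{lemma}

\begin{proof}
Enumerate the pieces over $M$ as $(\gamma_i)$. Put $x_0=x$ and $x_i=x_{i-1}+y_i$, where $y_i$ is an independent Gaussian vector with $E(y_i)=j_{\gamma_i}B_{\gamma_i}$. By \eqref{perturb} we can take $y_i$ so small that $T_{x_i}$ and $T_{x_{i-1}}$ differ by less than $2^{-i-1}\eps$ on $E(x_{i-1})$. Let $T$ be the continuous extension of $\lim T_{x_i}$.
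\end{proof}

The following is the central result of this section.

\begin{theorem}\label{scalar}
For every derivative $T\colon X_M\to X$ of $f$ there is a scalar $t$ such that $c_a(T)=t\mathbf 1_a$ for all tuples $a$ with entries in $M$.
\end{theorem}

When $E(x)\supset j_\gamma B_\gamma$, we abbreviate $c(T_xj_\gamma)$ to $c_\gamma(x)$. By \eqref{cont} and Proposition \ref{limit}(i), every derivative $T$ defined on the piece $(a,k)$ satisfies
\begin{equation}\label{approx}
\|c_a(T)-c_{a,k}(x)\|_1\lesssim\eps_k+\|(T-T_x)j_{a,k}\|.
\end{equation}
We need an estimate for the dependence of $c_\gamma(x)$ on $x$ which, unlike \eqref{perturb}, is independent of the dimension and can be summed over many pieces. Its proof uses the Gaussian rotation of Maurey and Pisier (see \cite{Pis89}).

\begin{lemma}\label{stable}
Let $\gamma_1,\dots,\gamma_q$ be pieces of distinct levels $k_1,\dots,k_q$, and let $\mu_i>0$. Let $G=(G^1,\dots,G^q)$ be standard Gaussian, with $G^i\in H_{n_i}$ and $n_i=2^{k_i}$. Put
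$$v=v(G)=\sum_i\mu_in_i^{-1}j_{\gamma_i}G^i.$$
If $y,y'$ are Gaussian vectors and the pair $(y,y')$ is independent of $G$, then
$$\sum_i\mu_i\|c_{\gamma_i}(y+v)-c_{\gamma_i}(y'+v)\|_1\lesssim\E\|y-y'\|+\sum_i\mu_i\eps_{k_i}.$$
\end{lemma}

\begin{proof}
For $z\in E(v)$ put
$$F(z)=\E\big[f(y+v/\sqrt2+z)-f(y'+v/\sqrt2+z)\big].$$
Then $F$ is smooth and $2$-Lipschitz, and $\|F(z)\|\le\E\|y-y'\|$. The operators $A_i(G)=DF(v(G)/\sqrt2)j_{\gamma_i}$ depend continuously on $G$, and their mean is $(T_{y+v}-T_{y'+v})j_{\gamma_i}$. By continuity we can choose measurable, countably valued functions $c^i(G)$ satisfying the conclusion of Proposition \ref{coeff} for $A_i(G)$, with $\|A\|$ replaced by $2$. By convexity of $w$ and \eqref{unique}, $\E c^i(G)$ is within $C\eps_{k_i}$ of $c_{\gamma_i}(y+v)-c_{\gamma_i}(y'+v)$. It is therefore enough to estimate $\sum_i\mu_i\|\E c^i(G)\|_1$.

Let $\tilde G$ be an independent copy of $G$, and put $G_t=G\sin t+\tilde G\cos t$. For each $t$, the vectors $G_t$ and $\dot G_t=G\cos t-\tilde G\sin t$ are independent standard Gaussian vectors. We have
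$$\sqrt2\,\big(F(v(G)/\sqrt2)-F(v(\tilde G)/\sqrt2)\big)=\sum_i\frac{\mu_i}{n_i}\int_0^{\pi/2}A_i(G_t)\dot G^i_t\,dt.$$
Replace $A_i(G_t)$ by $\sum_bc^i(G_t)(b)j_{b,k_i}$. By independence, this changes the right side by $\lesssim\sum_i\mu_i\eps_{k_i}$ in $L_1(X)$. The result is
$$Z=\sum_i\frac{\mu_i}{n_i}\sum_bj_{b,k_i}\big(\alpha^i(b)G^i-\beta^i(b)\tilde G^i\big),$$
where $\alpha^i=\int_0^{\pi/2}c^i(G_t)\cos t\,dt$ and $\beta^i=\int_0^{\pi/2}c^i(G_t)\sin t\,dt$. Thus
$$\E\|Z\|\lesssim\E\|y-y'\|+\sum_i\mu_i\eps_{k_i}.$$
Also $\|\alpha^i\|_1,\|\beta^i\|_1\lesssim1$ and $\E\alpha^i=\E c^i(G)$.

Let $p=p_{\gamma_i}$ and $Y_i=\sup_{0\le t\le2\pi}|p(G^i_t)-\E p(G^i)|$. Since $p$ is $1$-Lipschitz, $\E|p(G^i)-\E p(G^i)|\le1$ by the Gaussian Poincar\'e inequality. Moreover $\E|\frac{d}{dt}p(G^i_t)|\le1$ by independence. So $\E Y_i\lesssim1$. For all real $\alpha,\beta$,
$$p(\alpha G^i-\beta\tilde G^i)\ge(\alpha^2+\beta^2)^{1/2}\big(\E p(G^i)-Y_i\big).$$
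The pieces occurring in $Z$ are distinct. Hence \eqref{lower} gives
$$\sum_i\mu_i\E\|\alpha^i\|_1\lesssim\E\|Z\|+\sum_i\mu_i/n_i,$$
which completes the proof.
\end{proof}

\subsection{Fixed elements of the index structure}
Write $a\rightsquigarrow b$ if $c_a(T)(b)\ne0$ for some derivative $T$ of $f$. In that case $a$ and $b$ satisfy the same formulas, and we say that $a_i$ is \emph{sent} to $b_i$. An element of $\I$ is \emph{fixed} if it is never sent to a different element. Let $\nu$ be the largest strong limit cardinal not exceeding $\lambda$, counting $\aleph_0$ as a strong limit. Then $\lambda<\beth_\omega(\nu)$. The set $H(\nu)$ belongs to $\I$ and has size $\nu$, so $H(\nu)\subset\I$.

We call a cardinal $\mu\in\I$ \emph{settled} if $\mu$ and all ordinals below $\min\{\mu,\lambda\}$ are fixed.

\begin{lemma}\label{forth}
The following statements hold.
\begin{itemize}
\item[(i)] If $a\rightsquigarrow b$ and $y\in\I$, then $a\cat y\rightsquigarrow b\cat y'$ for some $y'\in\I$.
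\item[(ii)] An element definable from fixed elements is fixed.
\item[(iii)] An ordinal is never sent to a smaller ordinal.
\item[(iv)] If $\mu$ is settled, so is $2^\mu$. In particular all ordinals below $\min\{\beth_\omega,\lambda\}$ are fixed.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $c_a(T)(b)\ne0$. Take $k$ large and approximate $Tj_{a,k}$ by some $T_xj_{a,k}$. By Lemma \ref{exist}, approximate $T_x$ by a derivative $T'$ whose full set contains $y$ and the entries of $a$. By \eqref{approx}, $c_a(T')(b)\ne0$. Now apply Proposition \ref{limit}(iii) to $a\cat y$.

(ii) Append the parameters of the definition, using (i).

(iii) Otherwise let $\alpha$ be the least ordinal which is sent to some $\alpha'<\alpha$. Appending $\alpha'$ shows that $\alpha'$ is sent to an ordinal below $\alpha'$, a contradiction.

(iv) The cardinal $2^\mu$ is fixed by (ii), so we may assume that $\mu<\lambda$. Let $F$ be the $<^*$-least injection of $2^\mu$ into the power set of $\mu$. Suppose that $\xi<\min\{2^\mu,\lambda\}$ is sent to $\xi'\neq\xi$. Append $\mu$ and an ordinal $\zeta$ in the symmetric difference of $F(\xi)$ and $F(\xi')$. Both are fixed, so the formula $\zeta\in F(\xi)$ is not preserved, which is impossible. The last assertion follows because $\aleph_0$ is settled by (ii).
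\end{proof}

To pass beyond a strong limit cardinal we use that $f$ is Lipschitz on the whole space.

\begin{lemma}\label{key}
Let $\theta$ be a fixed regular cardinal with $\aleph_\omega<\theta\le\nu$. Then $\theta$ is settled.
\end{lemma}

\begin{proof}
By Solovay's theorem on splitting stationary sets \cite[Theorem 8.10]{Jec03}, there is $g\colon\theta\to\theta$ such that
$$\{\delta<\theta\colon\cf\delta=\aleph_m,\ g(\delta)=\xi\}$$
is stationary for all $1\le m<\omega$ and $\xi<\theta$. We take the $<^*$-least such $g$, so that it is definable from $\theta$.

Suppose that $a\rightsquigarrow b$ sends some $\xi<\theta$ to $\xi'\ne\xi$. By Lemma \ref{forth}(i) we may assume that $\theta$ is an entry of $a$. Take a derivative $T_0$ with $|c_a(T_0)(b)|=2\kappa>0$. By \eqref{perturb} and \eqref{approx} there are a Gaussian vector $x_0$ and $\varrho>0$ such that
\begin{equation}\label{mass}
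|c_a(T)(b)|\ge\kappa
\end{equation}
whenever $y$ is a Gaussian vector independent of $x_0$ with $\E\|y\|\le\varrho$, and $T$ is a derivative, defined on the pieces of $a$, which is sufficiently close to $T_{x_0+y}$ on $E(x_0+y)$.

\emph{Step 1: an upper bound.}
Let $D$ and $h$ be large integers, depending only on $\kappa$. Put $N=D^h$ and $\mu=\varrho/(2N)$. Choose an unbounded set $\Omega\subset\theta$ on which $k(\cdot)$ is constant. Choose levels $k_1<\dots<k_N$ with $\eps_{k_i}\le1/N$ and $k_1\ge k(a\cat\alpha)$ for $\alpha\in\Omega$. For a partial function $P$ from $\{1,\dots,N\}$ to $\Omega$, and for $i$ in its domain, put
$$x(P)=x_0+\mu\sum_{i\in\operatorname{dom}P}2^{-k_i}j_{a\cat P(i),k_i}G^i,\qquad c_i(P)=c_{a\cat P(i),k_i}(x(P)).$$
Here the $G^i$ are standard Gaussian, independent of each other and of $x_0$.

A \emph{string} is a finite sequence in $\Omega$. For a string $P$ of length at most $N$, and for $i<j$ in its domain, let
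$$\Delta_P(i,j)=\|c_i(P|j)-c_i(P|(j-1))\|_1,$$
where $P|j$ is the initial segment of length $j$. Apply Lemma \ref{stable} with $v$ the sum of the first $j-1$ terms, $y=x_0$, and $y'$ equal to $x_0$ plus the $j$-th term. It gives $\sum_{i<j}\Delta_P(i,j)\lesssim1$ for each $j$. Hence
\begin{equation}\label{upper}
\sum_{i<j\le N}\Delta_P(i,j)\lesssim N\qquad\text{for every string $P$ of length }N.
\end{equation}

We will contradict this by proving the following statement for $r=0,\dots,h$.

\smallskip
\noindent$(*_r)$ \emph{Let $\mathcal Q$ be a nonempty family of fewer than $\aleph_\omega$ strings of a common length $q\le N-D^r$, and let $\beta<\theta$. There is a string $P'$ of length $D^r$, with entries above $\beta$, such that}
$$\sum_{q<i<j\le q+D^r}\Delta_{Q\cat P'}(i,j)\ge\frac{\kappa}{2}\,rD^r\qquad\text{for all }Q\in\mathcal Q.$$

Indeed, $(*_h)$ with $q=0$ contradicts \eqref{upper} if $h$ is large. The statement $(*_0)$ is trivial. We assume $(*_r)$ and prove $(*_{r+1})$. Put $m=D^r$, and let $|\mathcal Q|\le\aleph_s$ with $s<\omega$.

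\emph{Step 2: cofinal sequences of strings.}
Let $C$ be the set of $\delta<\theta$ with the following property: if $P$ has values below $\delta$, then every ordinal below $\theta$ which occurs in a tuple in the support of some $c_i(P)$ is below $\delta$. Supports are countable, so $C$ contains a closed unbounded set. Take $\delta_0<\theta$ above $\beta$ and above all entries of members of $\mathcal Q$.

For $l=1,\dots,D$ we choose successively an ordinal $\delta_l\in C$ and a sequence $\sigma_l=(\sigma_l(p))_{p<\omega_{s+l}}$ of strings of length $m$, such that:
\begin{itemize}
\item[(a)] $\sigma_l$ is increasing, meaning that all entries of $\sigma_l(p)$ precede all entries of $\sigma_l(p')$ when $p<p'$. Its entries exceed $\delta_{l-1}$ and have supremum $\delta_l$.
\item[(b)] $g(\delta_l)=\xi$.
\item[(c)] Each $\sigma_l(p)$ satisfies the inequality of $(*_r)$ for the family of all strings $Q\cat\sigma_1(p_1)\cat\cdots\cat\sigma_{l-1}(p_{l-1})$ with $Q\in\mathcal Q$.
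\end{itemize}
This is possible. The family in (c) has size at most $\aleph_{s+l-1}$, so by $(*_r)$ there are suitable strings above any bound. The limits of such strings form a closed unbounded set. We pick $\delta_l>\delta_{l-1}$ in this set and in $C$, with cofinality $\aleph_{s+l}$ and with $g(\delta_l)=\xi$.

Each $\sigma_l$ belongs to $H(\nu)\subset\I$. Let $d=a\cat(\sigma_1,\dots,\sigma_D)\in\T$. Take $k\ge k(d)$ with $\eps_k\le1/N$. With a new independent standard Gaussian $G$, put
$$v=\mu m\sqrt D\;2^{-k}j_{d,k}G.$$

\emph{Step 3: choice of one string from each sequence.}
Given $Q\in\mathcal Q$ and $p_1,\dots,p_D$, let
$$P=Q\cat\sigma_1(p_1)\cat\cdots\cat\sigma_D(p_D).$$
Let $K_l$ be the set of positions occupied by $\sigma_l(p_l)$. Let $P_l$ be the initial segment of $P$ ending with $K_l$, and let $P^l$ be the partial function obtained from $P$ by removing $K_l$ from its domain. The measure
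$$m_l=c_{d,k}(x(P^l)+v)$$
does not depend on $p_l$. We choose $p_1,\dots,p_D$ so that the following holds for all $Q\in\mathcal Q$ and all $l$.
\begin{itemize}
\item[(d)] Suppose that a tuple in the support of $m_l$ has, in the position of $\sigma_l$, an increasing $\omega_{s+l}$-sequence $\sigma'$ of $m$-tuples of ordinals with supremum greater than $\delta_l$. Then all entries of $\sigma'(p_l)$ exceed $\delta_l$.
\end{itemize}
To do so, choose them in the order $p_D,\dots,p_1$. When $p_{l+1},\dots,p_D$ have been chosen, there are at most $\aleph_{s+l-1}$ possibilities for $Q,p_1,\dots,p_{l-1}$ and $\sigma'$. Each of them excludes a bounded set of values of $p_l<\omega_{s+l}$. So one value serves for all of them.

\emph{Step 4: a lower bound.}
Fix $Q\in\mathcal Q$. By Lemma \ref{exist}, take a derivative $T$ as close as we wish to $T_{x(P)+v}$, whose full set contains the entries of $d$ and $P$ and the ordinals $p_l$. Since $\E\|x(P)+v-x_0\|\le2N\mu=\varrho$, we may assume \eqref{mass}.

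We apply Lemma \ref{stable} twice, together with \eqref{approx}. First we use the single piece $(d,k)$, with $y=x(P)$ and $y'=x(P^l)$. Then we use the $Dm$ pieces in positions $K_1\cup\dots\cup K_D$, with $y=x(Q)$ and $y'=x(Q)+v$. We obtain
\begin{gather}
\|c_d(T)-m_l\|_1\lesssim D^{-1/2}\qquad(1\le l\le D),\label{first}\\
\sum_l\sum_{i\in K_l}\|c_{a\cat P(i)}(T)-c_i(P)\|_1\lesssim m\sqrt D.\label{second}
\end{gather}

Consider a tuple $b\cat(\sigma_1',\dots,\sigma'_D)$ in the support of $c_d(T)$. It satisfies the same formulas as $d$, and $\theta$ is fixed. So $\sigma'_l$ is an increasing $\omega_{s+l}$-sequence of $m$-tuples of ordinals, whose supremum $\delta_l'<\theta$ satisfies $g(\delta'_l)=\xi'$. Hence $\delta'_l\ne\delta_l$. Appending $\delta_l$ and using Lemma \ref{forth}(iii), we get $\delta'_l>\delta_l$.

Let $i\in K_l$, say $P(i)$ is the $e$-th entry of $\sigma_l(p_l)$. The ordinal $p_l<\aleph_\omega$ is fixed by Lemma \ref{forth}(iv). Apply Proposition \ref{limit}(ii) and (iii) to the tuple $d\cat p_l\cat P(i)$. It follows that $c_{a\cat P(i)}(T)$ is the image of $c_d(T)$ under the map
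$$b'\cat(\sigma'_1,\dots,\sigma_D')\longmapsto b'\cat\big(e\text{-th entry of }\sigma'_l(p_l)\big).$$
Put $Z_l=\{b\cat\alpha\colon\delta_l\le\alpha<\theta\}$. The tuples beginning with $b$ have total $c_d(T)$-measure $c_a(T)(b)$. By (d) and the previous paragraph, those in the support of $c_d(T)$ which are not mapped into $Z_l$ lie outside the support of $m_l$. So \eqref{mass} and \eqref{first} give
$$|c_{a\cat P(i)}(T)(Z_l)|\ge\kappa-O(D^{-1/2}).$$
On the other hand $c_i(P_l)(Z_l)=0$, because $P_l$ has values below $\delta_l\in C$. Together with \eqref{second}, for large $D$ this yields
$$\sum_l\sum_{i\in K_l}\|c_i(P)-c_i(P_l)\|_1\ge Dm\big(\kappa-O(D^{-1/2})\big)\ge\frac\kappa2D^{r+1}.$$
By telescoping, the pairs $i<j$ lying in different sets $K_l$ contribute at least $\kappa D^{r+1}/2$ to $\sum\Delta_P(i,j)$. By (c), the pairs lying in the same set contribute at least $\kappa rD^{r+1}/2$ in total. Thus $P'=\sigma_1(p_1)\cat\cdots\cat\sigma_D(p_D)$ satisfies $(*_{r+1})$.
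\end{proof}

\begin{proof}[Proof of Theorem \ref{scalar}]
We first show that $\nu$ is settled. It is definable, hence fixed. If $\nu\le\beth_\omega$, Lemma \ref{forth}(iv) applies. If $\nu>\beth_\omega$ is regular, Lemma \ref{key} applies.

Suppose that $\nu>\beth_\omega$ is singular. The cardinal $\max\{\cf\nu,\aleph_\omega\}^+<\nu$ is definable, so it is settled by Lemma \ref{key}. Take the $<^*$-least sequence of length $\cf\nu$ which is cofinal in $\nu$ and consists of regular cardinals between $\aleph_\omega$ and $\nu$. Its terms are fixed by Lemma \ref{forth}(ii), hence settled by Lemma \ref{key}. So $\nu$ is settled in this case too.

Since $\lambda<\beth_\omega(\nu)$, finitely many applications of Lemma \ref{forth}(iv) show that all ordinals below $\lambda$ are fixed. Using the bijection of $\lambda$ onto $\I$, all elements of $\I$ are fixed. Thus $c_a(T)=t_a\mathbf 1_a$ for some scalars $t_a$. By Proposition \ref{limit}(iii), $t_a$ does not change when an entry is deleted. Any two tuples have a common extension, so $t_a$ is constant.
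\end{proof}

\subsection{Lipschitz retracts of $X$}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
The density and the Schur and Radon--Nikod\'ym properties were established in section 3.

(1) Let $Y$ be an infinite-dimensional subspace. By the Schur property there is an isomorphic embedding $v\colon\ell_1\to Y$. Put $F_k=ve_k(S_{2^k})$, and take a Gaussian vector $x_k$ with $E(x_k)=F_k$.

Let $N_k\ni0$ be a finite $\zeta$-net of a ball of $F_k$ centered at $0$. If $f$ is $k$-Lipschitz and fixes $N_k$, then $\|f(z)-z\|\le(k+1)\zeta$ on this ball, and $\|f(z)-z\|\le(k+1)\|z\|$ everywhere. By \eqref{stein}, a large enough ball and a small enough $\zeta$ ensure that
$$\|T_{x_k}-\Id|_{F_k}\|\le1/k$$
for all such $f$. This property survives multiplying $x_k$ and $N_k$ by the same positive number. We may therefore assume that $N_k$ lies in the ball of radius $1/k$. Then $N=\bigcup_kN_k$ can be enumerated as a null sequence in $Y$.

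Let $f$ be $K$-Lipschitz, $K\ge1$, and let it fix $N$. Let $E$ be the closed linear span of $f(X)$, and let $q\colon X\to X/E$ be the quotient map. Suppose that $X/E$ is infinite-dimensional. Choose a full set $M$ such that $X_M\supset v(\ell_1)$ and $q|_{X_M}$ is not compact.

For $k\ge K$, apply Lemma \ref{exist}, Theorem \ref{scalar} and Proposition \ref{compact} to $f/K$. We obtain an operator $T\colon X_M\to E$ and a scalar $t$ such that $\|T\|\le K$, $\|(T-\Id)|_{F_k}\|\le2/k$, $T-t\,\Id$ is compact, and \eqref{small} holds. Hence
$$|1-t|\;\E\|ve_kG_k\|\lesssim(1/k+K\eps_k)2^k\|v\|.$$
Since $\E\|ve_kG_k\|\gtrsim2^k/\|v^{-1}\|$, we have $t\ne0$ if $k$ is large. But $qT=0$, so $q|_{X_M}=-t^{-1}q(T-t\,\Id)$ is compact. This is a contradiction.

(2) Subspaces of finite dimension or codimension are complemented. The converse is (1), applied to a Lipschitz retraction onto an infinite-dimensional subspace.

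(3) If $f$ is linear and $\|f\|\le1$, then $f|_{X_M}$ is a derivative of $f$ for each full $M$. So $(f-t_M\Id)|_{X_M}$ is compact for some scalar $t_M$. The spaces $X_M$ are infinite-dimensional and any two lie in a third, so $t_M=t$ does not depend on $M$. Thus $f-t\,\Id$ is compact on every separable subspace, and therefore compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $P$ be a projection of $\mathcal F(X)$ onto a subspace $Z\supset\delta(N)$. Let $\beta_X\colon\mathcal F(X)\to X$ be the barycenter map, which is a bounded linear left inverse of $\delta$. The Lipschitz map $\beta_XP\delta$ fixes $N$ and has range in $\beta_XZ$. By Theorem \ref{main}(1), the closure of $\beta_XZ$ has finite codimension in $X$, so $Z$ has density $\lambda$. Taking $Z=\mathcal F(A)$ gives the assertion about $\mathcal F$-Lipschitz retracts $A$. For the last assertion, enlarge $N$ to a subspace of density $\alpha$.
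\end{proof}

\begin{remark}
The Lipschitz condition is used at arbitrarily small scales, both in Lemma \ref{exist} and in Lemma \ref{stable}. We do not know whether Theorem \ref{main}(2) remains true, for this or some other nonseparable space, when Lipschitz retractions are replaced by uniformly continuous ones.
\end{remark}

\begin{thebibliography}{BHMSY19}

\bibitem[AH11]{AH11} S.~A. Argyros and R.~G. Haydon, \emph{A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011), 1--54.

\bibitem[BHMSY19]{BHMSY19} S.~Ben-David, P.~Hrube\v{s}, S.~Moran, A.~Shpilka and A.~Yehudayoff, \emph{Learnability can be undecidable}, Nat. Mach. Intell. 1 (2019), 44--48.

\bibitem[BL00]{BL00} Y.~Benyamini and J.~Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol.~1}, Amer. Math. Soc., 2000.

\bibitem[BP83]{BP83} J.~Bourgain and G.~Pisier, \emph{A construction of $\mathcal L_\infty$-spaces and related Banach spaces}, Bol. Soc. Brasil. Mat. 14 (1983), 109--123.

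\bibitem[Enf73]{Enf73} P.~Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. 130 (1973), 309--317.

\bibitem[Glu81]{Glu81} E.~D. Gluskin, \emph{The diameter of the Minkowski compactum is roughly equal to $n$}, Funct. Anal. Appl. 15 (1981), 57--58.

\bibitem[GK03]{GK03} G.~Godefroy and N.~J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. 159 (2003), 121--141.

\bibitem[GM93]{GM93} W.~T. Gowers and B.~Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem[HMu07]{HMu07} U.~Haagerup and M.~Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}, J. Funct. Anal. 250 (2007), 588--624.

\bibitem[HP93]{HP93} U.~Haagerup and G.~Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. 71 (1993), 889--925.

\bibitem[HQ22]{HQ22} P.~H\'ajek and A.~Quilis, \emph{Lipschitz retractions and complementation properties of Banach spaces}, J. Funct. Anal. 283 (2022); arXiv:2106.13554.

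\bibitem[HQ23]{HQ23} P.~H\'ajek and A.~Quilis, \emph{A complete metric space without non-trivial separable Lipschitz retracts}, J. Funct. Anal. 285 (2023); arXiv:2206.10279.

\bibitem[HM82]{HM82} S.~Heinrich and P.~Mankiewicz, \emph{Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces}, Studia Math. 73 (1982), 225--251.

\bibitem[Jec03]{Jec03} T.~Jech, \emph{Set theory}, third millennium edition, Springer, 2003.

\bibitem[Kal11]{Kal11} N.~J. Kalton, \emph{Lipschitz and uniform embeddings into $\ell_\infty$}, Fund. Math. 212 (2011), 53--69.

\bibitem[KS\'S18]{KSS18} P.~Koszmider, S.~Shelah and M.~\'Swi\c{e}tek, \emph{There is no bound on sizes of indecomposable Banach spaces}, Adv. Math. 323 (2018), 745--783.

\bibitem[Kur51]{Kur51} K.~Kuratowski, \emph{Sur une caract\'erisation des alephs}, Fund. Math. 38 (1951), 14--17.

\bibitem[Lin64]{Lin64} J.~Lindenstrauss, \emph{On nonlinear projections in Banach spaces}, Michigan Math. J. 11 (1964), 263--287.

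\bibitem[LA13]{LA13} J.~L\'opez-Abad, \emph{A Bourgain--Pisier construction for general Banach spaces}, J. Funct. Anal. 265 (2013); arXiv:1210.5728.

\bibitem[LP86]{LP86} F.~Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I Math. 303 (1986), 289--292.

\bibitem[Mec19]{Mec19} E.~Meckes, \emph{The random matrix theory of the classical compact groups}, Cambridge Univ. Press, 2019.

\bibitem[Pis83]{Pis83} G.~Pisier, \emph{Counterexamples to a conjecture of Grothendieck}, Acta Math. 151 (1983), 181--208.

\bibitem[Pis89]{Pis89} G.~Pisier, \emph{The volume of convex bodies and Banach space geometry}, Cambridge Univ. Press, 1989.

\bibitem[Sua26]{Sua26} J.~Su\'arez de la Fuente, \emph{Separable $\mathcal L_\infty$-spaces with Kalton's property $Q$}, arXiv:2611.12764.

\bibitem[Sza83]{Sza83} S.~J. Szarek, \emph{The finite dimensional basis problem with an appendix on nets of Grassmann manifolds}, Acta Math. 151 (1983), 153--179.

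\bibitem[VPH65]{VPH65} P.~Vop\v{e}nka, A.~Pultr and Z.~Hedrl\'in, \emph{A rigid relation exists on any set}, Comment. Math. Univ. Carolinae 6 (1965), 149--155.

\end{thebibliography}

\end{document}
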